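\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\im}{\sqrt{-1}\,}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
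\title[Endomorphisms of dominant topological degree]
{Endomorphisms of dominant topological degree on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Endomorphisms of dominant topological degree which are \'etale outside a
totally invariant divisor are classified on arbitrary compact complex
manifolds, up to finite \'etale coverings. They come from expanding
automorphisms of nilpotent Lie groups. The hypothesis on ramification
holds automatically if the algebraic dimension is zero or if the canonical
bundle is pseudo-effective. It is also proved that a meromorphic self-map of
dominant topological degree forces the fundamental group to be virtually
nilpotent.
\end{abstract}

\subjclass[2020]{32H50, 32J18, 37F80, 22E25}
\keywords{endomorphism, non-K\"ahler manifold, nilmanifold, torus action}
\maketitle

\section{Introduction}

Manifolds are assumed to be connected, and an \emph{endomorphism} of a compact
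complex manifold is a surjective holomorphic self-map. Structure theorems for
manifolds with non-invertible endomorphisms are available for surfaces
(\cite{FN}), homogeneous manifolds (\cite{Ca}), and non-algebraic K\"ahler
threefolds (\cite{HP}). For polarized or int-amplified endomorphisms, there are
such theorems for projective manifolds (\cite{Fa}, \cite{Me}) and K\"ahler
manifolds (\cite{Zo}, \cite{MaZ}) of any dimension. The proofs depend on the
classification of surfaces, on a given group action, or on positive cohomology
classes. A general compact complex manifold offers none of these. The only
structure theorem known to us in that generality is a recent one of J.~Zhang
\cite{Zj} on uniformly expanding maps, and it does not cover even the power
maps of Hopf manifolds.

Let \(X\) be a compact complex manifold of dimension \(n>0\) with a Hermitian
form \(\omega\). Following Vu \cite{Vu}, we say that a dominant meromorphic
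self-map \(f\) of \(X\) has \emph{dominant topological degree} if
\[
\deg f>\limsup_{k\to\infty}
\Bigl(\int_X (f^k)^*\omega^{n-1}\wedge\omega\Bigr)^{1/k}.
\]
An endomorphism of a K\"ahler manifold has this property exactly when it is
int-amplified (cf.\ \cite{MaZ}, Section~2). Vu constructed the equilibrium
measure of such a map without the K\"ahler condition. Our subject is the problem
of determining the manifolds and the maps themselves.

The answer is expressed by \emph{nil-toric manifolds}
(cf.\ Definition~\ref{dfn:niltoric} below). Such a manifold is a
compactification, prescribed by a fan, of a double coset space
\(\Lambda\backslash G/H\). Here \(G\) is the complexification of a real nilpotent
Lie group \(N\), \(\Lambda\) is a lattice of \(N\), and \(H\) is a complex subgroup
of \(G\). Nilmanifolds with left-invariant complex structures, toric manifolds,
diagonal Hopf manifolds, and Calabi--Eckmann manifolds are examples. An
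automorphism of \(N\) compatible with these data defines a \emph{monomial
endomorphism}. Our principal result is the following.

\begin{theorem}\label{ThA}
Let \(f\) be an endomorphism of a compact complex manifold \(X\), and let \(D\) be
a reduced divisor, possibly zero, such that \(f^{-1}(D)=D\) and \(f\) is \'etale
over \(X\setminus D\). Then \(f\) has dominant topological degree if and only if
there exist a finite \'etale Galois covering \(\varpi\colon X'\to X\) and an
endomorphism \(f'\) of \(X'\) with the following properties\emph{:}
\begin{enumerate}
\item \(\varpi\circ f'=f\circ\varpi\).
\item \(X'\) is a nil-toric manifold with boundary \(\varpi^{-1}(D)\).
\item \(f'\) is the monomial endomorphism defined by an expanding automorphism.
\end{enumerate}
In this case, \(D\) has normal crossings, \(K_X+D\) is torsion, and the universal
covering space of \(X\setminus D\) is biholomorphic to \(\CC^n\).
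\end{theorem}

For projective \(X\), this hypothesis on ramification was studied by
Hwang--Nakayama \cite{HN}, Meng--Zhang \cite{MZg}, and Meng--Zhong \cite{MZo},
who obtained toric manifolds in the rationally connected case, and by
Moraga--Y\'a\~nez--Yeong \cite{MYY}, who obtained toric fibrations over abelian
varieties and allowed singularities. None of these results is used here. It is
natural to expect that the same manifolds appear whatever the ramification is:

\begin{conjecture}\label{conj}
A compact complex manifold with an endomorphism of dominant topological degree
has a finite \'etale covering which is nil-toric.
\end{conjecture}

For rationally connected projective manifolds, this amounts to the int-amplified
form of Fakhruddin's question on toric varieties (\cite{Fa}, Question~4.4). We do
not prove the conjecture in general. The next theorem, which has no hypothesis
on ramification, proves its consequence for the fundamental group, and proves the
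conjecture itself for two classes of manifolds.

\begin{theorem}\label{ThB}
Let \(f\) be a dominant meromorphic self-map of a compact complex manifold \(X\).
Assume that \(f\) has dominant topological degree. Then\emph{:}
\begin{enumerate}
\item \label{ThB:1} \(\pi_1(X)\) has a nilpotent subgroup of finite index.
\item \label{ThB:2} If \(f\) is holomorphic and \(X\) has algebraic dimension zero,
then a finite \'etale Galois covering of \(X\) is nil-toric, and \(f\) lifts to the
monomial endomorphism defined by an expanding automorphism.
\item \label{ThB:3} If \(f\) is holomorphic, then the following are
equivalent\emph{:}
\begin{enumerate}
\item \(K_X\) is pseudo-effective.
\item \(f\) is \'etale.
\item \(X\) is a complex infra-nilmanifold and \(f\) is an expanding affine map.
\end{enumerate}
\end{enumerate}
\end{theorem}

The projective and K\"ahler cases of \eqref{ThB:3}, where only quotients of tori
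occur, are found in \cite{Fa}, \cite{Me}, and \cite{Zo}. J.~Zhang's theorem
\cite{Zj} gives the conclusion (c) when \(f\) is uniformly expanding. It is a
special case of \eqref{ThB:3}, since an expanding map is \'etale and has dominant
topological degree. His proof starts from the topological classification of
expanding maps (\cite{Sh}, \cite{Fr}, \cite{Gr}). That classification does not
apply to our maps, which are known to expand only on average and which, in
Theorem~\ref{ThA}, are coverings of a non-compact manifold.

\subsection*{Notation and Conventions}

The degree of \(f\) is denoted by \(d\), and the unit disc by \(\Delta\). The letter
\(C\) stands for positive constants which may change from line to line. Lengths and
norms on \(X\), and on covering spaces of its open subsets, are taken with respect
to \(\omega\). A line bundle is \emph{pseudo-effective} if it has a singular
Hermitian metric with non-negative curvature current.

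Nilpotent Lie groups are connected and simply connected. For such a real group
\(N\), the complexification \(G\) is a unipotent algebraic group. The Lie algebras
of \(N\), \(G\), \(H\) are written \(\fn\), \(\fg\), \(\fh\). An automorphism
\(\varphi\) of \(N\) and the induced automorphisms of \(G\), \(\fn\), \(\fg\) are
denoted by the same letter. We call \(\varphi\) \emph{expanding} if all its
eigenvalues on \(\fn\) have absolute value greater than one.

We use Malcev's theory in the following form (cf.\ \cite{Ra}, Chapter~II). A
finitely generated torsion-free nilpotent group \(\Lambda\) is a cocompact lattice
in a unique \(N\), its \emph{Malcev completion}, and is Zariski dense in \(G\). An
injective endomorphism of \(\Lambda\) extends uniquely to an automorphism
\(\varphi\) of \(N\), and a unipotent representation of \(\Lambda\) extends uniquely
to an algebraic representation of \(G\). If \(\varphi\) is expanding, then the
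increasing union \(\bigcup_{k\ge0}\varphi^{-k}(\Lambda)\) is dense in \(N\), because
\(\Lambda\) is cocompact. We also use Gromov's theorem \cite{Gr}: a finitely
generated group of polynomial growth is virtually nilpotent.

A \emph{complex infra-nilmanifold} is a quotient \(\Gamma\backslash N\), where \(N\)
carries a left-invariant complex structure and \(\Gamma\) is a freely acting group
of holomorphic affine transformations containing a lattice of \(N\) with finite
index.

\section{Preliminary results}

Let \(f\) be a dominant meromorphic self-map of \(X\). Near a general point \(y\), the
power \(f^k\) has \(d^k\) inverse branches \(g\), and we set
\(E_k(y):=\sum_g\|dg(y)\|^2\). By a change of variables, the integrals
\(\int(f^k)^*\omega^{n-1}\wedge\omega\) and \(\int E_k\,\omega^n\) agree up to a
factor bounded above and below. So \(f\) has dominant topological degree if and
only if
\begin{equation}\label{eq:dom}
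\int_X E_k\,\omega^n\le C\delta^k\quad(k\ge1)
\qquad\text{for some } 0<\delta<d.
\end{equation}
We keep the letter \(\delta\) for such a number. For an endomorphism, the property
is unchanged when \(f\) is lifted to a finite \'etale covering. It is also unchanged
when \(f\) is replaced with a power, since \(f^*\omega\le C\omega\).

\begin{lemma}\label{lem:div}
Let \(f\) be an endomorphism of dominant topological degree.
\begin{enumerate}
\item \label{lem:div:1} If \(K_X\) is pseudo-effective, then \(f\) is \'etale.
\item \label{lem:div:2} Let \(D\) be a reduced divisor with prime components
\(D_1,\dots,D_r\) such that \(f^{-1}(D)\subset D\). Then
\(f^*D_{\sigma(i)}=m_iD_i\) for a permutation \(\sigma\) and positive integers
\(m_i\). In particular, \(f^{-1}(D)=D\). If \(\sigma\) is the identity, then
\(m_i\ge2\) for all \(i\).
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Ga}, we may choose \(\omega\) with
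\(\partial\bar\partial\omega^{n-1}=0\). For a line bundle \(L\) with a Chern form
\(\theta\), the number \(\deg_kL:=\int\theta\wedge(f^k)^*\omega^{n-1}\) depends only
on \(L\) and \(k\). It is \(O(\delta^k)\) for fixed \(L\), it is non-negative for
pseudo-effective \(L\), and \(\deg_k((f^k)^*L)=d^k\deg_0L\). Moreover, \(\deg_0\) is
positive on non-zero effective divisors.

\eqref{lem:div:1}: For the ramification divisor \(R\), we have
\(K_X=(f^{k+1})^*K_X+\sum_{j=0}^k(f^j)^*R\). Hence \(K_X-(f^k)^*R\) is
pseudo-effective, and \(d^k\deg_0R\le\deg_kK_X\le C\delta^k\). This forces \(R=0\).

\eqref{lem:div:2}: The hypersurface \(f^{-1}(D_i)\) is a union of components of
\(D\), one of which is mapped onto \(D_i\). Since there are finitely many
components, \(f\) permutes them, and the first assertion follows. If \(\sigma\) is
the identity, then \(d^k\deg_0D_i=m_i^k\deg_kD_i\le Cm_i^k\delta^k\), so
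\(m_i\ge d/\delta>1\).
\end{proof}

\begin{remark}
The proof of \eqref{lem:div:1} is a Hermitian version of the computation with the
ramification formula made for polarized endomorphisms in \cite{NZ}, Theorem~3.2.
Gauduchon metrics are used in the same way in \cite{Vu}.
\end{remark}

In the situation of Lemma~\ref{lem:div}, \eqref{lem:div:2}, we call \(f\)
\emph{adapted} to \(D\) if \(\sigma\) is the identity. Some power of \(f\) is adapted.
Suppose that \(f\) is adapted, and put \(u_i:=-\log\|s_i\|\), where \(s_i\) is a
section defining \(D_i\) and the norm is smooth. Then \(u_i\circ f-m_iu_i\) is
bounded. Hence \(\rho_i:=\lim_k m_i^{-k}u_i\circ f^k\) is a continuous function on
\(X\setminus D\), and
\begin{equation}\label{eq:green}
\rho_i\ge0,\qquad \rho_i=-\log\|s_i\|+O(1),\qquad \rho_i\circ f=m_i\rho_i.
\end{equation}
The sum \(\rho:=\sum\rho_i\) is a proper function on \(X\setminus D\) with
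\(\rho\circ f\ge2\rho\); it is zero if \(D=0\). For general \(f\), we define
\(\rho_i\) and \(\rho\) by any adapted power. The choice of the power is immaterial.

The next lemma turns the integral bound \eqref{eq:dom} into pointwise bounds.

\begin{lemma}\label{lem:eps}
Let \(B\) be the unit ball of \(\CC^n\). There exist positive numbers \(r_0\),
\(\varepsilon_0\), and \(C\) such that every holomorphic map \(g\colon B\to X\) with
\(E:=\int_B\|dg\|^2\le\varepsilon_0\) satisfies \(\|dg\|^2\le CE\) on \(r_0B\).
\end{lemma}

\begin{proof}
We use two known facts. First, if a holomorphic map \(u\) from a disc of radius
\(r\) to \(X\) has \(\int\|du\|^2\) less than a constant depending only on
\((X,\omega)\), then \(\|du(0)\|^2\le Cr^{-2}\int\|du\|^2\) (\cite{MS}, Lemma~4.3.1).
Second, there is \(\kappa=\kappa(n)\in(0,1)\) with the following property
(\cite{SW}; cf.\ \cite{DS}, Section~1.4). Suppose that a germ of holomorphic
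function at a point of \(\CC^n\) extends to the disc of radius \(r\), with modulus at
most \(M\), on at least half of the lines through the point, in the sense of the
Fubini--Study measure. Then it extends to the ball of radius \(\kappa r\), with
modulus at most \(2M\).

Put \(r_0:=\kappa/16\). By Fubini's theorem, there is a point \(y\in r_0B\) with
\(\int_B\|dg(z)\|^2|z-y|^{2-2n}\le CE\). In polar coordinates, this bounds the mean
value of \(\int\|dg\|^2\) over the linear discs of radius \(1/2\) centered at \(y\).
So the latter integral is at most \(CE\) for at least half of these discs. If
\(\varepsilon_0\) is small, the first fact shows that \(g\) maps the concentric discs
of radius \(1/4\) into the ball of radius \(C\sqrt E\) around \(g(y)\). This ball lies
well inside a chart of a fixed finite atlas. By the second fact and the identity
theorem, \(g\) maps the ball of radius \(\kappa/4\) around \(y\) into a ball of radius
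\(C\sqrt E\) in that chart. Cauchy's estimates finish the proof.
\end{proof}

The first assertion of Theorem~\ref{ThB} needs only \eqref{eq:dom}:

\begin{proposition}\label{prop:pi1}
If \(X\) has a dominant meromorphic self-map \(f\) of dominant topological degree,
then \(\pi_1(X)\) has polynomial growth.
\end{proposition}

\begin{proof}
Take smooth loops \(c_1,\dots,c_m\) with a common base point which represent a
symmetric generating set. Using finitely many real vector fields which span every
tangent space, we obtain a smooth family of diffeomorphisms \(\Phi_t\) of \(X\),
parametrized by a closed Euclidean ball, such that \(\Phi_0\) is the identity and
\(t\mapsto\Phi_t(x)\) is a submersion for each \(x\). The image of the Lebesgue
measure under this submersion is at most \(C\omega^n\), uniformly in \(x\).

Fix \(k\). Outside a nowhere dense analytic subset \(Z_k\), the map \(f^k\) is a
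\(d^k\)-sheeted covering whose total space avoids the indeterminacy locus \(I_k\) of
\(f^k\). For almost every \(t\), the loops \(\Phi_t\circ c_j\) avoid \(Z_k\). Since
\(\sum_g\|dg\|\le(d^kE_k)^{1/2}\), the total length of all their lifts has mean value
at most \(C(d\delta)^{k/2}\) with respect to \(t\), by \eqref{eq:dom}. Choose \(t\) for
which this bound holds.

A word of length at most \(\ell\) in the loops \(\Phi_t\circ c_j\) then has \(d^k\)
lifts of total length at most \(C\ell(d\delta)^{k/2}\). One of them has length at
most \(C\ell(\delta/d)^{k/2}\). For a suitable \(k=O(\log\ell)\), this is less than
the injectivity radius of \(X\). Two such short lifts with the same end points are
homotopic in \(X\). They are homotopic in \(X\setminus I_k\) as well, because \(I_k\)
has complex codimension at least two. Applying \(f^k\), we see that the two words
are equal in \(\pi_1(X)\). Therefore, the words of length at most \(\ell\) represent
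at most \(d^{2k}=\ell^{O(1)}\) elements.
\end{proof}

We now construct the models. Let \(\Lambda\) be a lattice in a nilpotent Lie group
\(N\), and let \(H\) be a connected complex subgroup of \(G\) with \(\fn\cap\fh=0\). Let
\(\xi_1,\dots,\xi_r\) be central elements of \(\fn\) with \(\exp\xi_i\in\Lambda\), and
let \(\ft\) be their real span. We set
\[
U:=\Lambda\backslash G/H,\qquad V:=\fg/(\fn+\fh),\qquad v_i:=[\im\xi_i]\in V,
\]
where \(V\) is a real vector space. Let \(o\) denote the base point of \(G/H\) and also
its image in \(U\). The torus \(T:=(\CC^*)^r\) acts on \(U\), the element
\((e^{2\pi\im\tau_i})\) acting as \(\exp(\sum\tau_i\xi_i)\). For
\(I\subset\{1,\dots,r\}\), we write \(T_I\) for the subtorus \((\CC^*)^I\).

\begin{lemma}\label{lem:nu}
Assume that \(v_1,\dots,v_r\) span \(V\). Then \(N\) acts freely and properly on
\(G/H\), so that \(U\) is a complex manifold. There is a proper surjection
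\(\nu\colon U\to V\), whose fibers are the images of the \(N\)-orbits, such that
\(\nu(o)=0\) and
\begin{equation}\label{eq:nu}
\nu(t\cdot u)=\nu(u)-\frac1{2\pi}\sum_i(\log|t_i|)\,v_i
\qquad(t\in T,\ u\in U).
\end{equation}
\end{lemma}

\begin{proof}
Choose a subspace \(V'\subset\im\ft\) mapped isomorphically onto \(V\). The Lie algebra
of \(L:=N\times\exp V'\) is complementary to \(\fh\), so \(L\cap H\) is trivial. If two
subalgebras span a nilpotent Lie algebra, then the product of the corresponding
subgroups is the whole group, as one sees by induction after dividing by the
center. Thus \(L\to G/H\) is a diffeomorphism, and we let \(\nu\) be induced by the
projection \(L\to V'\simeq V\). Write \(\eta\in\im\ft\) as \(\eta'+\eta_1+\eta_2\) with
\(\eta'\in V'\), \(\eta_1\in\fn\), \(\eta_2\in\fh\). Since \(\eta_1+\eta_2\) is central,
\(\eta_1\) and \(\eta_2\) commute. Hence
\(\exp(\eta)aH=a\exp(\eta_1)\exp(\eta')H\) for \(a\in L\), which gives \eqref{eq:nu}.
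\end{proof}

\begin{dfn}\label{dfn:niltoric}
Let \(\SK\) be a simplicial complex with vertex set \(\{1,\dots,r\}\), containing the
empty set, such that:
\begin{enumerate}
\item[(i)] For \(I\in\SK\) and real numbers \(a_i\), the element
\(\exp(\sum_{i\in I}a_i\xi_i)\) belongs to \(\Lambda\) only if all \(a_i\) are integers.
\item[(ii)] Every vector of \(V\) is uniquely of the form \(\sum a_iv_i\) with
\(a_i\ge0\) and \(\{i\mid a_i>0\}\in\SK\). In other words, \(\SK\) and the \(v_i\) form a
complete simplicial fan.
\end{enumerate}
For \(I\in\SK\), the action of \(T_I\) on \(U\) is free and proper by (i), (ii), and
Lemma~\ref{lem:nu}. Let \(X_I\) be the quotient of \(\CC^I\times U\) by the relation
\((ts,u)\sim(t,s\cdot u)\), \(s\in T_I\). Then \(X_\emptyset=U\), and \(X_J\) is a dense
open subset of \(X_I\) for \(J\subset I\). The space \(X\) obtained by gluing \(X_I\) and
\(X_J\) along \(X_{I\cap J}\), for all \(I,J\in\SK\), is called a \emph{nil-toric
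manifold}. Its \emph{boundary} is \(D:=X\setminus U\), which is the sum of the prime
divisors \(D_i=\{t_i=0\}\).

Let \(\varphi\) be an automorphism of \(N\) such that \(\varphi(\Lambda)\subset\Lambda\),
\(\varphi(H)=H\), and \(\varphi(\xi_i)=m_i\xi_{\sigma(i)}\) for positive integers \(m_i\)
and an automorphism \(\sigma\) of \(\SK\). It induces a finite \'etale map \(U\to U\),
which extends to maps \(X_I\to X_{\sigma(I)}\) by \(t_i\mapsto t_i^{m_i}\). The
resulting map \(f_\varphi\colon X\to X\) is called the \emph{monomial endomorphism}
defined by \(\varphi\).
\end{dfn}

\begin{proposition}\label{prop:model}
A nil-toric manifold is a compact complex manifold. If \(\varphi\) is expanding,
then \(f_\varphi\) has dominant topological degree.
\end{proposition}

\begin{proof}
Suppose that a sequence \(u_k\in U\) converges to a point at which \(t_i=0\) exactly
for \(i\in I\). By \eqref{eq:nu}, \(\nu(u_k)=\sum_{i\in I}a_{ik}v_i+O(1)\) with
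\(a_{ik}\to\infty\). The coordinates \(a_i\) in (ii) are Lipschitz functions on \(V\), so
the sequence determines \(I\). Hence all its limits lie in the manifold \(X_I\), and
they coincide. As \(U\) is dense, \(X\) is Hausdorff. By (ii), the images of the
compact sets \(\overline{\Delta}{}^I\times\nu^{-1}(0)\) cover \(U\). Therefore they cover
\(X\), and \(X\) is compact.

For the second assertion, we may assume that \(\sigma\) is the identity; then
\(m_i\ge2\). Let \(F\) be the automorphism of \(G/H\) induced by \(\varphi\). Since
\(F^{-k}(\exp(\eta)H)=\exp(\varphi^{-k}\eta)H\), the maps \(F^{-k}\) converge to \(o\) on
compact sets, with derivatives \(O(\theta^k)\) for some \(\theta<1\). On a small ball of
\(U\), the inverse branches \(g\) of \(f_\varphi^k\) are induced by the maps
\(\varphi^{-k}(\lambda)\circ F^{-k}\), \(\lambda\in\Lambda\). As \(\Lambda\backslash N\) is
compact, they take values in a fixed compact subset of \(U\) and have derivatives
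\(O(\theta^k)\).

Now \(X\) is covered by finitely many charts \((t,w)\mapsto[t,w]\), where
\(t\in\Delta^I\) and \(w\) runs over a small transversal to a \(T_I\)-orbit in \(U\). On such
a chart, the \(d^k\) inverse branches are \((t,w)\mapsto[(t_i^{1/m_i^k}),g(w)]\), with a
fixed local determination of the roots. Consequently,
\[
E_k\le Cd^k\Bigl(\theta^{2k}+\sum_{i\in I}m_i^{-2k}|t_i|^{2m_i^{-k}-2}\Bigr).
\]
The integral of the right-hand side is at most
\(Cd^k(\theta^{2k}+\sum m_i^{-k})\), which proves \eqref{eq:dom}.
\end{proof}

\begin{example}
(1) If \(r=0\), then \(V=0\), and \(X\) is the nilmanifold \(\Lambda\backslash N\) with a
left-invariant complex structure.

(2) If \(N\) is abelian, we recover the construction by which Ishida \cite{Is}
classified the compact complex manifolds with maximal torus actions.
Multiplication by any integer \(m\ge2\) can be taken as \(\varphi\). For instance, take
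\(N=\RR^{n+1}\), \(\Lambda=\ZZ^{n+1}\), and \(H=\CC\cdot(\alpha_1,\dots,\alpha_n,1)\), where
\(n\ge2\) and \(\operatorname{Im}\alpha_i>0\). Let \(\xi_1,\dots,\xi_n\) be the first \(n\)
basis vectors, and let \(\SK\) consist of the proper subsets of \(\{1,\dots,n\}\). Then
\(X\) is the diagonal Hopf manifold with multipliers \(e^{2\pi\im\alpha_i}\).

(3) Let \(\fn\) have a basis \(e_1,\dots,e_5\) whose only non-zero bracket is
\([e_1,e_2]=e_3\), and let \(\Lambda\) be generated by the \(\exp e_j\). Let \(\fh\) be
spanned by \(e_1+\im e_2\) and \(\alpha_1e_3+\alpha_2e_4+e_5\), where
\(\operatorname{Im}\alpha_i>0\). Take \(\xi_1=e_3\), \(\xi_2=e_4\), and
\(\SK=\{\emptyset,\{1\},\{2\}\}\). We get a bundle of Hopf surfaces over an elliptic
curve, and we can take \(\varphi=\operatorname{diag}(m,m,m^2,m^2,m^2)\).
\end{example}

\section{The complement of the invariant divisor}

In this section, \(f\) is an endomorphism of \(X\) of dominant topological degree,
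\(f^{-1}(D)=D\), and \(f\) is \'etale over \(U:=X\setminus D\). Let \(p\colon\tU\to U\) be
the universal covering and \(\Gamma\) its group of deck transformations. We regard
\(\rho_i\) and \(\rho\) also as functions on \(\tU\). A \emph{lift} of \(f^k\) is an
automorphism \(F\) of \(\tU\) with \(p\circ F=f^k\circ p\). It defines an injective
endomorphism \(\varphi_F\colon\gamma\mapsto F\gamma F^{-1}\) of \(\Gamma\), whose image
has index \(d^k\).

Nothing is known yet about the singularities of \(D\). To control \(U\) near \(D\), we
fix a finite subanalytic triangulation of \(X\) in which \(D\) is a subcomplex
(\cite{Hi}). Its existence shows that \(\Gamma\) is finitely generated. Choose one
lift to \(\tU\) of each open simplex contained in \(U\), and let \(P\) be the union of
these lifts. Then \(P\) meets every \(\Gamma\)-orbit exactly once. A subset of \(\tU\) is
called \emph{narrow} if it is covered by finitely many \(\Gamma\)-translates of \(P\).
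The aim of the section is to prove:

\begin{theorem}\label{thm:unif}
There exist a biholomorphism \(\tU\simeq\CC^n\), a nilpotent Lie group \(N\), and a
transitive algebraic action of its complexification \(G\) on \(\CC^n\) such
that\emph{:}
\begin{enumerate}
\item \label{thm:unif:1} \(N\) acts freely and properly. The intersection
\(\Gamma\cap N\) in \(\Aut(\tU)\) is a lattice of \(N\) and a normal subgroup of finite
index in \(\Gamma\).
\item \label{thm:unif:2} For each lift \(F\) of \(f^k\), \(k\ge0\), there is an
automorphism \(\varphi_F\) of \(N\) with \(F\circ a=\varphi_F(a)\circ F\) for all
\(a\in G\). It is expanding if \(k\ge1\).
\item \label{thm:unif:3} On each narrow set, \(|z|\le C(1+\rho(z))^C\) for a constant
\(C\).
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:narrow}
\begin{enumerate}
\item \label{lem:narrow:1} Let \(u\colon M\to X\) be a real analytic map and
\(A\subset M\) a relatively compact subanalytic set with \(u(A)\subset U\). Then any
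continuous lift \(A\to\tU\) of \(u|_A\) has narrow image.
\item \label{lem:narrow:2} A lift of \(f^k\) maps narrow sets to narrow sets.
\item \label{lem:narrow:3} A subset of \(\tU\) is relatively compact if and only if it
is narrow and \(\rho\) is bounded on it.
\end{enumerate}
\end{lemma}

\begin{proof}
For an open simplex \(S\), the relatively compact subanalytic set \(A\cap u^{-1}(S)\)
has finitely many connected components (cf.\ \cite{BM}). Each is mapped into a
single lift of \(S\). This proves \eqref{lem:narrow:1}. Taking \(u=f^k\) and \(A=S\), we
get \eqref{lem:narrow:2}. Taking small balls for \(A\), we see that compact sets are
narrow. Conversely, for an open simplex \(S\subset U\), the set \(\overline S\cap U\) is
convex in barycentric coordinates, so the chosen lift of \(S\) extends continuously
to it. Since \(\overline S\cap\{\rho\le t\}\) is compact for each \(t\), the set
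\(P\cap\{\rho\le t\}\) is relatively compact.
\end{proof}

In the next four statements, \(f\) is assumed to be adapted to \(D\), \(F\) is any lift
of \(f\), and \(\varphi=\varphi_F\).

\begin{lemma}\label{lem:good}
Let \(Z\subset\tU\) be compact. There is a constant \(C\) such that, for all \(k\ge1\)
and all small \(\varepsilon>0\), the set of \(\beta\in\Gamma\) with
\(\sup_Z\|d(F^{-k}\beta)\|>\varepsilon\) is a union of at most
\(C\varepsilon^{-2}\delta^k\) cosets \(\varphi^k(\Gamma)\beta\). On the other hand, a
subgroup \(\Lambda\) of finite index meets at least \(d^k/[\Gamma:\Lambda]\) of the
cosets of \(\varphi^k(\Gamma)\).
\end{lemma}

\begin{proof}
We have \(F^{-k}\varphi^k(\alpha)\beta=\alpha F^{-k}\beta\) for \(\alpha\in\Gamma\). On a
small ball, the maps \(p\circ F^{-k}\beta\), one for each coset, are the inverse
branches of \(f^k\) composed with \(p\). By \eqref{eq:dom}, the integrals of
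\(\|d(F^{-k}\beta)\|^2\) over the ball add up to at most \(C\delta^k\). Cover \(Z\) by
finitely many balls of the form \(r_0B\) and apply Lemma~\ref{lem:eps}. This gives the
first assertion. The second follows from
\([\Gamma:\Lambda]\,[\Lambda:\Lambda\cap\varphi^k(\Gamma)]\ge d^k\).
\end{proof}

Let \(\Lambda\subset\Gamma\) be a subgroup of finite index with
\(\varphi(\Lambda)\subset\Lambda\). Choose a finite union \(P_\Lambda\) of translates of
\(P\) meeting every \(\Lambda\)-orbit exactly once, and define \(c\colon\tU\to\Lambda\) by
\(z\in c(z)P_\Lambda\). A set is narrow if and only if \(c\) takes finitely many values
on it. By Lemma~\ref{lem:narrow}, \eqref{lem:narrow:2}, there is a finite set
\(\Sigma\subset\Lambda\) such that
\begin{equation}\label{eq:c}
c(\lambda z)=\lambda c(z),\qquad c(Fz)\in\varphi(c(z))\Sigma
\qquad(\lambda\in\Lambda,\ z\in\tU).
\end{equation}

\begin{proposition}\label{prop:nilp}
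The group \(\Gamma\) is virtually nilpotent. If the subgroup \(\Lambda\) above is
torsion-free and nilpotent, then \(\varphi\) is expanding on its Malcev completion.
\end{proposition}

\begin{proof}
Fix \(z_0\in P_\Lambda\) and a finite symmetric generating set of \(\Lambda\). Let \(Z\) be
a compact set containing, for each generator \(\alpha\), a path of length at most \(M\)
from \(z_0\) to \(\alpha z_0\). The set \(Z_0:=P_\Lambda\cap\{\rho\le\rho(z_0)\}\) is
relatively compact, and so is its \(\eta\)-neighborhood \(Z_1\) for some \(\eta>0\).
Enlarge \(\Sigma\) so that it contains \(c(Z_1)\). By \eqref{eq:c},
\[
c(F^kZ_1)\subset S_k:=\varphi^k(\Sigma)\varphi^{k-1}(\Sigma)\cdots\Sigma.
\]

Let \(\lambda=\alpha_1\cdots\alpha_j\) be a word of length \(j\le\ell\), with \(\ell\) large.
Apply Lemma~\ref{lem:good} with \(\varepsilon=\eta/(2M\ell)\). The elements \(\beta\) for
which one of the products \(\beta\alpha_1\cdots\alpha_i\), \(0\le i<j\), belongs to the
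exceptional set of that lemma fill at most \(C\ell^3\delta^k\) cosets. For a suitable
\(k=O(\log\ell)\), independent of \(\lambda\), this number is less than
\(d^k/[\Gamma:\Lambda]\). Hence there is \(\beta\in\Lambda\) such that
\[
\dist(F^{-k}\beta z_0,\,F^{-k}\beta\lambda z_0)<\eta.
\]
Multiplying \(\beta\) on the left by an element of \(\varphi^k(\Lambda)\), we may assume
that the first point is in \(P_\Lambda\). It is then in \(Z_0\), since
\(\rho\circ F^{-1}\le\rho\). Thus both points are in \(Z_1\), so \(\beta=c(\beta z_0)\) and
\(\beta\lambda=c(\beta\lambda z_0)\) belong to \(S_k\). We have shown that
\begin{equation}\label{eq:ball}
\lambda\in S_k^{-1}S_k\quad\text{for every \(\lambda\in\Lambda\) of length at most
\(\ell\), where }k=O(\log\ell).
\end{equation}

Since \(S_k\) has at most \(|\Sigma|^{k+1}\) elements, the case \(\Lambda=\Gamma\) shows that
\(\Gamma\) has polynomial growth. So it is virtually nilpotent.

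Let \(\Lambda\) be torsion-free and nilpotent. Suppose that \(\varphi\) has an eigenvalue
\(\mu\) on \(\fn/[\fn,\fn]\) with \(|\mu|\le1\). Then there is a non-zero homomorphism
\(\chi\colon\Lambda\to\CC\) with \(\chi\circ\varphi=\mu\chi\), and \(|\chi|\le C(k+1)\) on
\(S_k\). By \eqref{eq:ball}, \(j\chi(\lambda)=\chi(\lambda^j)=O(\log j)\) for every
\(\lambda\), which is impossible. The remaining eigenvalues on \(\fn\) are products of
those on \(\fn/[\fn,\fn]\). Therefore, \(\varphi\) is expanding.
\end{proof}

For \(e\ge1\), let \(\Gamma^e\) be the subgroup generated by the \(e\)-th powers. It is
normal, and is mapped into itself by every endomorphism of \(\Gamma\). It has finite
index, since a finitely generated virtually nilpotent torsion group is finite.
Every subgroup of finite index contains some \(\Gamma^e\). For the rest of this
section, \(\Lambda=\Gamma^e\) is chosen torsion-free and nilpotent, and \(N\) is its
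Malcev completion. We give \(N\) a left-invariant Riemannian metric and write \(|a|\)
for the distance from \(a\in N\) to the unit.

\begin{lemma}\label{lem:h}
There is a map \(h\colon\tU\to N\), not necessarily continuous, such that
\(h(\lambda z)=\lambda h(z)\) for \(\lambda\in\Lambda\) and \(h(Fz)=\varphi(h(z))\).
Moreover, a subset of \(\tU\) is narrow if and only if \(h\) is bounded on it. In
particular, it is relatively compact if and only if both \(h\) and \(\rho\) are bounded
on it.
\end{lemma}

\begin{proof}
By \eqref{eq:c}, consecutive terms of the sequence \(\varphi^{-k}(c(F^kz))\) differ by
right multiplication by an element of \(\varphi^{-k-1}(\Sigma)\). These elements tend to
the unit exponentially fast. So the sequence converges to a point \(h(z)\), at a
uniformly bounded distance from \(c(z)\). The assertions follow from \eqref{eq:c} and
Lemma~\ref{lem:narrow}, \eqref{lem:narrow:3}.
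\end{proof}

\begin{proposition}\label{prop:attr}
There exist \(k\ge1\) and \(\beta\in\Lambda\) such that \(\Phi:=F^{-k}\beta\) has an
attracting fixed point whose basin is the whole of \(\tU\).
\end{proposition}

\begin{proof}
The set \(Z_0:=P_\Lambda\cap\{\rho\le1\}\) is non-empty and relatively compact. Fix
\(z_0\in Z_0\), put \(R:=\sup_{Z_0}|h|\), and set
\[
Z:=\{z\in\tU\mid |h(z)|\le3R+1,\ \rho(z)\le1\}.
\]
This set contains \(Z_0\) and is relatively compact. Choose \(\eta,M>0\) and a compact set
\(Z'\) which contains the \(\eta\)-neighborhood of \(Z_0\), as well as paths of length at
most \(M\) from \(z_0\) to all the points of \(Z\). Take a small \(\varepsilon\) with
\(\varepsilon(M+\eta)<\eta/2\). For large \(k\), the map \(\varphi^{-k}\) at least halves
distances in \(N\), and Lemma~\ref{lem:good} gives \(\beta\in\Lambda\) with
\(\|d\Phi\|\le\varepsilon\) on \(Z'\). As in the proof of Proposition~\ref{prop:nilp}, we
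may assume that \(y:=\Phi z_0\in Z_0\).

From \(h(\Phi z)=\varphi^{-k}(\beta h(z))\), by comparing \(z\) with \(z_0\), we obtain
\[
|h(\Phi z)|\le R+\tfrac12\bigl(|h(z)|+R\bigr).
\]
We also have \(\rho(\Phi z)\le\rho(z)/2\). Hence every forward orbit of \(\Phi\) enters
\(Z\). Next, \(\Phi(Z)\) is contained in the ball of radius \(\varepsilon M\) around \(y\). In
particular, \(\Phi\) maps the ball of radius \(\eta\) around \(y\) into the ball of radius
\(\eta/2\), and there it multiplies lengths by at most \(\varepsilon<1\). So it has an
attracting fixed point to which all the orbits converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
In \emph{Steps}~1--4, we replace \(f\) with an adapted power and choose, by
Proposition~\ref{prop:attr}, a lift \(F\) such that \(F^{-1}\) has a globally attracting
fixed point. We write \(\varphi=\varphi_F\), and \(h\) is the map of Lemma~\ref{lem:h} for
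this \(F\).

\emph{Step}~1. \emph{Coordinates on \(\tU\)}:
By the Poincar\'e--Dulac theorem (cf.\ \cite{RR}, Appendix), an invertible attracting
germ is conjugate to a triangular polynomial automorphism of \(\CC^n\) which attracts
every point to \(0\); the powers of a triangular automorphism have bounded degree. As
both basins are the whole space, the conjugacy extends to a biholomorphism
\(\tU\simeq\CC^n\). We use it as an identification. The coordinates of all the maps
\(F^j\), \(j\in\ZZ\), span a finite-dimensional space \(\SE\) of polynomials, on which the
powers of the operator \(u\mapsto u\circ F^{-1}\) tend to zero. Hence there exist
\(\theta<1<A\) and \(q\) such that
\begin{equation}\label{eq:growth}
|F^{-j}z|\le C\theta^j(1+|z|)^q,\qquad |F^jz|\le CA^j(1+|z|)^q\qquad(j\ge0).
\end{equation}
Let \(z\) run over a narrow set, and let \(j\ge0\) be minimal with \(2^j\ge\rho(z)\). Then
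\(h(F^{-j}z)\) is bounded and \(\rho(F^{-j}z)\le1\). So \(F^{-j}z\) stays in a compact set,
and \(|z|\le CA^j\). This proves \eqref{thm:unif:3}.

\emph{Step}~2. \emph{The elements of \(\Lambda\) are polynomial maps of bounded degree}:
For \(\lambda\in\Lambda\) and \(j\ge0\), Lemma~\ref{lem:h} and \eqref{eq:green} give
\begin{equation}\label{eq:conj}
h(F^{-j}\lambda F^jz)=\varphi^{-j}(\lambda)h(z),\qquad
\rho(F^{-j}\lambda F^jz)=\rho(z).
\end{equation}
Thus, for fixed \(\lambda\), the maps \(F^{-j}\lambda F^j\) are uniformly bounded on the
unit ball. By \eqref{eq:growth}, for any \(z\) there is \(j\le C\log(2+|z|)\) such that
\(F^{-j}z\) is in the unit ball. Writing
\(\lambda z=F^j(F^{-j}\lambda F^j)(F^{-j}z)\), we obtain
\(|\lambda z|\le C_\lambda A^j\le C_\lambda(2+|z|)^{C}\), where the exponent does not
depend on \(\lambda\). Liouville's theorem gives the assertion.

\emph{Step}~3. \emph{The action of \(G\)}:
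Let \(\SE'\) be the span of the polynomials \(u\circ\lambda\) for \(u\in\SE\) and
\(\lambda\in\Lambda\). It is finite-dimensional by \emph{Step}~2. It is stable under
\(\Lambda\), and also under \(F\), because \(\lambda F^{-1}=F^{-1}\varphi(\lambda)\).
Evaluation embeds \(\CC^n\) as a closed subvariety of the dual space of \(\SE'\), on which
\(\Lambda\) and \(F\) act linearly. We denote this linear action by \(\Pi\).

We may shrink \(\Lambda=\Gamma^e\) without changing \(N\) or \(h\). By the Lie--Kolchin
theorem, we may thus assume that \(\Pi(\Lambda)\) is triangular. The representations
\(\Pi\) and \(\Pi\circ\varphi\) of \(\Lambda\) are conjugate by \(\Pi(F)\). Hence \(\varphi\)
permutes the diagonal characters, and each of them satisfies
\(\chi\circ\varphi^j=\chi\) for some \(j\ge1\). Since \(\varphi\) is expanding,
\(\varphi^j-1\) has finite cokernel on \(\Lambda/[\Lambda,\Lambda]\). So \(\chi\) has finite
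order. Shrinking \(\Lambda\) once more, we may assume that \(\Pi(\Lambda)\) is unipotent.
Then \(\Pi\) extends to an algebraic representation of \(G\), which preserves the
subvariety \(\CC^n\) by the Zariski density of \(\Lambda\). For the same reason,
\(F\circ a=\varphi(a)\circ F\) for all \(a\in G\).

By \eqref{eq:conj}, we have \(h(az)=ah(z)\) for all \(a\) in the dense subgroup
\(\Lambda_\infty:=\bigcup_j\varphi^{-j}(\Lambda)\) of \(N\). Let \(W\subset\tU\) be open and
relatively compact. The set \(\{a\in N\mid aW\cap W\ne\emptyset\}\) is open, and its
intersection with \(\Lambda_\infty\) lies in the bounded set \(h(W)h(W)^{-1}\). So it is
bounded, and \(N\) acts properly. The action is free, as \(N\) has no non-trivial compact
subgroup.

\emph{Step}~4. \emph{Transitivity}:
The orbits of a unipotent group on an affine variety are closed (\cite{Ro},
Theorem~2). Assume that some \(G\)-orbit is not \(\CC^n\). Its ideal is non-zero and is a
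union of finite-dimensional \(G\)-modules. So it contains a non-zero invariant
polynomial \(Q\), which is not constant. Since \(Q\) is \(\Lambda\)-invariant and
\(P_\Lambda\) is narrow, \eqref{thm:unif:3} gives \(|Q|\le C(1+\rho)^C\) on all of \(\tU\).
The elementary symmetric functions of the \(Q\circ\gamma\), for
\(\gamma\in\Lambda\backslash\Gamma\), are holomorphic functions on \(U\). By
\eqref{eq:green}, they grow at most like a power of a logarithm along \(D\). They
therefore extend to \(X\) and are constant. Then \(Q\) takes only finitely many values, a
contradiction.

\emph{Step}~5. \emph{Return to the original endomorphism}:
Let \(F_1\) be a lift of the original \(f\). Each \(F^j\) has the form \(\gamma F_1^l\) with
\(\gamma\in\Gamma\), and \(\Lambda\) is normal in \(\Gamma\). Hence, as a subgroup of
\(\Aut(\tU)\), \(\Lambda_\infty\) equals the increasing union
\(\bigcup_lF_1^{-l}\Lambda F_1^l\). This union is normalized by \(F_1\) and by \(\Gamma\). By
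properness, \(N\) is its closure for the compact-open topology. So every lift of every
\(f^k\), \(k\ge0\), normalizes \(N\). The relation in \eqref{thm:unif:2} extends from \(N\) to
\(G\) by analytic continuation. If \(k\ge1\), then Proposition~\ref{prop:nilp} applies to
a power of the lift, so the automorphism is expanding. Finally, \(\Gamma\cap N\) is
normal in \(\Gamma\) and contains \(\Lambda\) with finite index. This proves
\eqref{thm:unif:1} and \eqref{thm:unif:2}.
\end{proof}

\begin{remark}
Several of the arguments above have classical models. The counting in
Propositions~\ref{prop:pi1} and \ref{prop:nilp} is an averaged form of Franks' proof
of polynomial growth for expanding maps, and \(h\) imitates the semi-conjugacy of
\cite{Sh} and \cite{Fr}. Estimating inverse branches by areas of discs and by the
Sibony--Wong theorem goes back to \cite{BD} and \cite{DS}. The dense subgroup
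\(\Lambda_\infty\) is the main tool of \cite{Zj}, and normal forms at a repelling point
are used for Latt\`es maps in \cite{BL}.
\end{remark}

\section{Proofs of Theorems~\ref{ThA} and \ref{ThB}}

We keep the assumptions of the preceding section, and we now write
\(\Lambda:=\Gamma\cap N\). Let \(x\in D_i\) be a smooth point of \(D\). Take coordinates
\((t,w)\) centered at \(x\), defined near \(\overline\Delta\times\overline{\Delta}{}^{n-1}\),
in which \(D=\{t=0\}\). For \(\tau\) in the upper half plane, put \(t=e^{2\pi\im\tau}\), and
lift \((\tau,w)\mapsto(t,w)\) to a map \(\psi(\tau,w)\) into \(\tU\). Then
\(\psi(\tau+1,w)=\gamma\psi(\tau,w)\) for an element \(\gamma\in\Gamma\), called a
\emph{meridian} of \(D_i\). The meridians of \(D_i\) form a conjugacy class. The meridians
of all the components generate the kernel of \(\Gamma=\pi_1(U)\to\pi_1(X)\).

We shall use the following local form, which results from
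\(f^*D_{\sigma(i)}=m_iD_i\). Over a small polydisc around a general point of
\(D_{\sigma(i)}\), the map \(f\) is a disjoint union of maps
\begin{equation}\label{eq:local}
(t,w)\longmapsto(t^{m_i},w),
\end{equation}
where \(\{t=0\}\) in the source is a part of \(D_i\). We identify an element of \(\fg\) with
the holomorphic vector field which it defines on \(\tU\). The next proposition is
modeled on the nilpotent orbit theorem of Schmid \cite{Sc}.

\begin{proposition}\label{prop:orbit}
The meridian \(\gamma\) belongs to \(\Lambda\). For \(\xi:=\log\gamma\), we have
\[
\psi(\tau,w)=\exp(\tau\xi)\,\psi_0(t,w),
\]
where \(\psi_0\colon\Delta^n\to\tU\) is holomorphic and the vectors
\begin{equation}\label{eq:frame}
\xi(\psi_0)+2\pi\im t\frac{\partial\psi_0}{\partial t},\quad
\frac{\partial\psi_0}{\partial w_1},\ \dots,\
\frac{\partial\psi_0}{\partial w_{n-1}}
\end{equation}
are linearly independent at every point of \(\Delta^n\). Moreover, \(K_X+D\) is torsion.
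\end{proposition}

\begin{proof}
We may assume that \(f\) is adapted. Put \(e:=[\Gamma:\Lambda]\), and define \(\xi\in\fn\) by
\(\gamma^e=\exp(e\xi)\). The map \(\psi_0:=\exp(-\tau\xi)\psi\) has period \(e\) in \(\tau\).
The image under \(\psi\) of the strip \(0\le\operatorname{Re}\tau\le e\) is narrow, by
Lemma~\ref{lem:narrow}, \eqref{lem:narrow:1}, applied to polar coordinates in \(t\).
Furthermore, \(\rho\circ\psi\le C(1+\operatorname{Im}\tau)\). By Theorem~\ref{thm:unif},
\eqref{thm:unif:3}, and because the action of \(G\) is algebraic, \(\psi_0\) grows at most
polynomially in \(\operatorname{Im}\tau\). Hence it is a holomorphic function of
\(t':=e^{2\pi\im\tau/e}\) and \(w\) on the whole polydisc, with values in \(\CC^n\).

The standard volume form \(\Omega\) of \(\CC^n\) is \(G\)-invariant, since the Jacobian
determinant defines a character of the unipotent group \(G\). By transitivity and
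Theorem~\ref{thm:unif}, \eqref{thm:unif:2}, every deck transformation and every lift of
\(f\) multiplies \(\Omega\) by a constant. Thus \(\Omega^{\otimes e}\) descends to a nowhere
vanishing pluricanonical form on \(U\), and \(f^*\) multiplies it by a non-zero constant.
We have \(\psi^*\Omega=J(t',w)\,d\tau\wedge dw\), where \(J\) is the determinant of the
vectors \eqref{eq:frame}. Here \(t\,\partial/\partial t=e^{-1}t'\,\partial/\partial t'\), so
\(J\) is holomorphic. As \(J\ne0\) for \(t'\ne0\), it is the product of \(t'^b\) and a unit for
some integer \(b\ge0\). Therefore, \(\Omega^{\otimes e}\) extends to a holomorphic section of
\(e(K_X+D)\), which vanishes to order \(b\) along \(D_i\). By \eqref{eq:local}, its pullback
by \(f\) vanishes to order \(m_ib\). Since \(m_i\ge2\), we get \(b=0\). So \(J\) is a unit, and
\(e(K_X+D)\) is trivial.

It remains to compare \(\gamma\) with \(\exp\xi\). As \(\gamma\) commutes with \(\gamma^e\), the
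automorphism \(\varphi_\gamma\) fixes \(\xi\). Hence \(\gamma':=\exp(-\xi)\gamma\) commutes with
\(\exp(\tau\xi)\) for all \(\tau\in\CC\). The substitution \(\tau\mapsto\tau+1\) changes
\(\psi_0\) into \(\gamma'\psi_0\). Letting \(t'\to0\), we see that \(\gamma'\) fixes
\(\psi_0(0,w)\), and thus all the points \(\exp(\tau\xi)\psi_0(0,w)\). These points fill an
open set, because \(J(0,w)\ne0\). Consequently, \(\gamma'\) is the identity. Thus
\(\gamma=\exp\xi\in\Lambda\), and \(\psi_0\) is a function of \((t,w)\).
\end{proof}

By Proposition~\ref{prop:orbit}, the covering \(\Lambda\backslash\tU\to U\) extends to a
finite \'etale Galois covering \(\varpi\colon X'\to X\). Since
\(\varphi_F(\Lambda)\subset\Lambda\) for each lift \(F\), the endomorphism \(f\) lifts to an
endomorphism \(f'\) of \(X'\). In the next two lemmas, we replace \((X,D,f)\) with
\((X',\varpi^{-1}(D),f')\), so that \(\Gamma=\Lambda\). The local description in
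Proposition~\ref{prop:orbit} is not affected by this.

\begin{lemma}\label{lem:central}
Each component \(D_i\) has only one meridian \(\exp\xi_i\), and \(\xi_i\) is central in
\(\fn\). For every lift \(F\) of \(f\), we have \(\varphi_F(\xi_i)=m_i\xi_{\sigma(i)}\).
\end{lemma}

\begin{proof}
The logarithms of the meridians of \(D_i\) form an \(\Ad(\Lambda)\)-orbit \(M_i\). It is
discrete, being contained in \(\log\Lambda\). Let \(\psi\) and \(\gamma\) be taken at a general
point of \(D_{\sigma(i)}\). By \eqref{eq:local}, \(F^{-1}\psi(m_i\tau,w)\) is a lift of the
same kind at a point of \(D_i\), and its meridian is \(F^{-1}\gamma^{m_i}F\). Hence
\begin{equation}\label{eq:mer}
m_i\,\varphi_F^{-1}(M_{\sigma(i)})\subset M_i.
\end{equation}
So it suffices to prove that any \(\xi\in M_i\) is central, and for this we may assume
that \(f\) is adapted. By \eqref{eq:mer}, \(m_i\varphi_F^{-1}(\xi)=\Ad(\alpha)\xi\) for some
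\(\alpha\in\Lambda\). Replacing \(F\) with \(F\alpha\), we may assume that
\(\varphi_F(\xi)=m_i\xi\). For \(\lambda\in\Lambda\), the elements
\[
m_i^k\,\varphi_F^{-k}(\Ad(\lambda)\xi)=\Ad(\varphi_F^{-k}(\lambda))\,\xi
\]
belong to \(M_i\) and converge to \(\xi\). They equal \(\xi\) for large \(k\), which means that
\(\Ad(\lambda)\xi=\xi\). Since \(\Lambda\) is Zariski dense, \(\xi\) is central.
\end{proof}

Each \(\xi_i\) now descends to a vector field on \(U\). As in Section~2, these vector
fields define an action of \(T=(\CC^*)^r\) on \(U\).

\begin{lemma}\label{lem:torus}
The action of \(T\) extends holomorphically to \(X\). For \(x\in X\) and
\(I=\{i\mid x\in D_i\}\), there are coordinates \(((t_i)_{i\in I},w)\) centered at \(x\) in
which \(D_i=\{t_i=0\}\) and \(\xi_i=2\pi\im t_i\,\partial/\partial t_i\) for all \(i\in I\).
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:orbit} at a smooth point of \(D\) lying on \(D_j\). The vector
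field \(\xi_i\) is invariant under \(\exp(\tau\xi_j)\). So its coefficients with respect to
\(\partial/\partial\tau=2\pi\im t\,\partial/\partial t\) and the \(\partial/\partial w_l\) are the
coefficients of \(\xi_i(\psi_0)\) with respect to the basis \eqref{eq:frame}. They are
holomorphic in \((t,w)\). If \(i=j\), they equal \((1,0,\dots,0)\) for \(t=0\). By Hartogs'
theorem, \(\xi_i\) extends to \(X\), and the action extends because \(X\) is compact. The
\(i\)-th factor of \(T\) fixes \(D_i\) pointwise and acts with weight one in the normal
direction.

The compact torus \((S^1)^I\) fixes \(x\). By Cartan's linearization theorem, it acts
diagonally in suitable coordinates. The fixed locus of its \(i\)-th factor is then a
proper coordinate subspace containing the germ of \(D_i\). So it is a coordinate
hyperplane and coincides with that germ. Different indices give different
hyperplanes, and the weights have been determined above.
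\end{proof}

We can now recover the fan, as Ishida \cite{Is} does for maximal torus actions.

\begin{proof}[Proof of Theorem~\ref{ThA}]
The ``if'' part is Proposition~\ref{prop:model}. Assume that \(f\) has dominant
topological degree. The last assertions of the theorem are contained in
Lemma~\ref{lem:torus}, Proposition~\ref{prop:orbit}, and Theorem~\ref{thm:unif}. As
above, we replace \(X\) with \(X'\), so that \(\Gamma=\Lambda\). Let \(\SK\) be the set of all
\(I\) with \(\bigcap_{i\in I}D_i\ne\emptyset\). We rescale the charts of
Lemma~\ref{lem:torus} so that each contains the closed unit polydisc. Finitely many of
the open polydiscs cover \(X\). Hence there is a compact set \(Z\subset U\) such that
\begin{equation}\label{eq:cover}
U=\bigcup_{I\in\SK}\bigl(T_I\cap\overline{\Delta}{}^I\bigr)\cdot Z.
\end{equation}

\emph{Step}~1. \emph{The subgroup \(H\) and the map \(\nu\)}:
Let \(F\) be a lift of \(f\) and \(\varphi=\varphi_F\). Take \(z_0\in\tU\) and write
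\(Fz_0=a_0z_0\) with \(a_0\in G\). Some power of the map \(a\mapsto\varphi^{-1}(aa_0^{-1})\) is
a contraction for a right-invariant metric of \(G\). So the map has a fixed point \(a\),
and \(o:=az_0\) is fixed by \(F\). Let \(H\) be the stabilizer of \(o\). It is connected, being
an algebraic subgroup of \(G\). We have \(\varphi(H)=H\), and \(\fn\cap\fh=0\) because \(N\)
acts freely. Thus \(U=\Lambda\backslash G/H\), and \(f|_U\) is induced by \(\varphi\).

By \eqref{eq:cover}, the real unipotent group \(N':=N\cdot\exp(\im\ft)\) acts cocompactly on
\(\tU=\RR^{2n}\). If one of its orbits were not open, then the real polynomials vanishing
on that orbit would form a non-zero ideal. This ideal would contain a non-constant
\(N'\)-invariant polynomial, which would be bounded on \(\RR^{2n}\). This is impossible.
Hence \(\fg=\fn+\im\ft+\fh\), and Lemma~\ref{lem:nu} gives the map \(\nu\colon U\to V\).

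In \emph{Steps}~2 and 3, we replace \(f\) with an adapted power, and \(F\) and \(\varphi\)
with the corresponding powers.

\emph{Step}~2. \emph{For \(I\in\SK\), the action \(T_I\times U\to U\) extends to a holomorphic
map \(\CC^I\times U\to X\). The pullback of \(D_i\) by this map is the reduced divisor
\(\{t_i=0\}\) for \(i\in I\), and is zero for \(i\notin I\)}:
Let \(W\) be the largest open subset of \(U\) such that this holds over \(\CC^I\times W\). It
is \(T\)-stable. By Lemma~\ref{lem:torus}, there is a point lying on \(D_i\) exactly for
\(i\in I\). For \(u\in U\) near this point, the chart gives the extension for
\(t\in\Delta^I\), and the action of \(T_I\) on \(X\) then gives it for \(t\in\CC^I\). So \(W\) is not
empty. By \eqref{eq:nu}, it meets \(\nu^{-1}(0)\). Moreover, \(f(W)\subset W\), because \(f\) is
\'etale on \(U\), \(f(t\cdot u)=(t_i^{m_i})\cdot f(u)\), and \(f^*D_i=m_iD_i\).

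Let \(u=p(z)\) be any point of \(U\). The points
\(p(\varphi^{-k}(\lambda)F^{-k}z)\), \(\lambda\in\Lambda\), belong to \(f^{-k}(u)\). They accumulate
at every point of \(p(No)=\nu^{-1}(0)\) as \(k\to\infty\), since \(F^{-k}z\to o\) and
\(\bigcup_k\varphi^{-k}(\Lambda)\) is dense in \(N\). So some of them lie in \(W\), and
\(u\in W\).

\emph{Step}~3. \emph{The conditions of Definition~\ref{dfn:niltoric}}:
If \(\exp(\sum_{i\in I}a_i\xi_i)\in\Lambda\), then this element acts trivially on \(X\). For
\(I\in\SK\), Lemma~\ref{lem:torus} shows that the \(a_i\) are integers. This is (i).

By \eqref{eq:nu} and \eqref{eq:cover}, every vector of \(V\) lies within a bounded distance
of the closed cone \(\bigcup_{I\in\SK}\sum_{i\in I}\RR_{\ge0}v_i\). So this cone equals \(V\),
which is the existence part of (ii). For the uniqueness, consider the functions
\(\rho_j\) attached to the present components \(D_j\). By \eqref{eq:green}, they are
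invariant under all the groups \(F^{-k}\Lambda F^k\), and thus under \(N\) by continuity.
Hence \(\rho_j=\bar\rho_j\circ\nu\) for functions \(\bar\rho_j\) on \(V\). Let \(v=\sum a_iv_i\) be
an expression as in (ii). For \(s>0\), apply \emph{Step}~2 and \eqref{eq:green} to the
point \((e^{-2\pi sa_i})\cdot o\). We obtain
\[
\bar\rho_j(sv)=2\pi sa_j+O(1)\qquad(s\to\infty)
\]
for every \(j\). Therefore, \(v\) determines the \(a_j\).

\emph{Step}~4. \emph{Identification with the model}:
Let \(Y\) be the nil-toric manifold defined by these data. The maps of \emph{Step}~2 glue
to a holomorphic map \(Y\to X\) which is the identity on \(U\). It is surjective, since \(Y\)
is compact. Each of the \(r\) components of \(D\) is the image of one of the \(r\) boundary
components of \(Y\), so no divisor is contracted. A bimeromorphic morphism of compact
complex manifolds which contracts no divisor is an isomorphism. Hence \(Y\simeq X\).

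For the original \(f\), the permutation \(\sigma\) preserves \(\SK\), because
\(f(D_i)=D_{\sigma(i)}\). By \emph{Step}~1 and Lemma~\ref{lem:central}, the expanding
automorphism \(\varphi\) defines a monomial endomorphism \(f_\varphi\). It agrees with \(f\) on
\(U\), and thus on \(X\).
\end{proof}

\begin{remark}
If \(\pi_1(X)\) is finite, then the central elements \(\exp\xi_i\) generate a subgroup of
finite index in \(\Lambda\). In that case \(N\) is abelian, and \(X'\) is one of the manifolds
with maximal torus actions classified in \cite{Is}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{ThB}]
\eqref{ThB:1}: This follows from Proposition~\ref{prop:pi1} and Gromov's theorem.

\eqref{ThB:2}: A compact complex manifold of algebraic dimension zero contains only
finitely many prime divisors (\cite{Kr}). Let \(D\) be their sum. Then
\(f^{-1}(D)\subset D\), and equality holds by Lemma~\ref{lem:div}, \eqref{lem:div:2}. The
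ramification divisor is supported on \(D\), so Theorem~\ref{ThA} applies.

\eqref{ThB:3}: Condition (a) implies (b) by Lemma~\ref{lem:div}, \eqref{lem:div:1}, and
(c) clearly implies (b). Assume (b), and apply Theorem~\ref{ThA} with \(D=0\). Then \(K_X\) is
torsion, which gives (a). Moreover \(r=0\) and \(V=0\). So \(N\) acts simply transitively and
holomorphically on the universal covering space of \(X\), which is thereby identified with
\(N\) endowed with a left-invariant complex structure. By Theorem~\ref{thm:unif}, the deck
transformations and the lifts of \(f\) normalize the left translations, and hence are
affine. By the same theorem, \(\Gamma\cap N\) is a lattice of finite index in \(\Gamma\), and
the linear part of each lift of \(f\) is expanding. This is (c).
\end{proof}

\end{document}
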